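\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hypertexnames=false,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\PD}{\textup{\textsc{Propagate}}}
\newcommand{\RX}{\textup{\textsc{Relax}}}

\title{A Simple Data Structure for Incremental Approximate\\
All-Pairs Shortest Paths in Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
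\maketitle

\begin{abstract}
We give a short, self-contained proof of the main theorem of G\'orkiewicz and
Karczmarz~\cite{GK25}. For polynomially bounded weights, it says that
$(1+\eps)$-approximate all-pairs distances in a digraph undergoing edge
insertions can be maintained in
$\Ot(m^{3/2}n^{3/4})$\footnote{$\Ot(\cdot)$ hides factors polylogarithmic in
$n$. In informal bounds, $\eps$ is constant and the weights are polynomially
bounded. The theorems make neither assumption.}
total time deterministically, and in $\Ot(m^{4/3}n^{5/6})$ total time with
randomization against an adaptive adversary.

We derive both bounds from one deterministic data structure whose total update
time is $\Ot(mn)$. It handles an update by a single run of a lazy Dijkstra's
algorithm on pairs of vertices. The analysis rests on one new lemma, proved by
walking forward along a current shortest path and then backward along an old
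one.
\end{abstract}

\section{Introduction}
In the \emph{incremental all-pairs shortest paths} (APSP) problem, a weighted
digraph $G=(V,E)$ on $n$ vertices receives edge insertions and weight
decreases, and we have to keep track of its distance matrix. Efficiency is
measured by the \emph{total update time}, expressed in terms of $n$ and the
number $m$ of edges that $G$ has at the end.

Some randomized data structures are only guaranteed to work if the updates do
not depend on their earlier answers, that is, against an \emph{oblivious}
adversary. When a data structure is a subroutine of another algorithm, such
dependence is the rule, and one needs correctness against an \emph{adaptive}
adversary. Deterministic data structures provide it automatically.

\subsection{Incremental shortest paths}
All the results below concern $(1+\eps)$-approximate distances in directed
graphs.

\paragraph{Approximate SSSP.}
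The single-source problem (SSSP) can be solved deterministically in $\Ot(n^2)$
total time~\cite{PVW20}. For sparse graphs, Chechik and Zhang~\cite{CZ21}
obtained a deterministic $\Ot(m^{5/3})$ bound using a version of Dijkstra's
algorithm that propagates only large improvements. Kyng, Meierhans and Probst
Gutenberg~\cite{KMP22} lowered it to $\Ot(m^{3/2})$ by \emph{propagation
synchronization}: recently improved vertices are processed again, at times
dictated by a binary counter.

Liu~\cite{Liu25} then reached $m^{1+o(1)}$ deterministic total time, and Cui,
Li, Miao and Wang~\cite{CLMW26} improved the dependence of this bound on $\eps$.
Both algorithms are interior point methods built on the dynamic min-ratio cycle
data structure of~\cite{CKLMP24}.

\paragraph{Approximate APSP.}
Against an oblivious adversary, $\Ot(mn)$ total time was achieved by
Bernstein~\cite{Ber16}. Karczmarz and {\L}\k{a}cki gave deterministic bounds of
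$\Ot(n^3)$~\cite{KL20} and $\Ot(mn^{4/3})$~\cite{KL19}. G\'orkiewicz and
Karczmarz~\cite{GK25} improved on these for sparse graphs (see
Corollary~\ref{c:gk}). Their construction has several layers. They design an
SSSP data structure for insertions of edges leaving the source, and extend it to
certain batches of other edges. Then $2n$ copies of it exchange shortcut edges
with one another and with the dense data structure of~\cite{KL20}. The error
grows from phase to phase and is reduced by periodic resets, whose randomized
version needs a separate sampling argument.

Running~\cite{Liu25} or~\cite{CLMW26} from every source gives $m^{1+o(1)}n$
total time. This is the best previous bound against an adaptive adversary that
we know of, but its proof includes the entire min-ratio cycle machinery.

\subsection{Our contribution}
We show that the deterministic single-source method of~\cite{KMP22}, when run on
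\emph{pairs} of vertices and allowed to extend a path at either end, solves the
all-pairs problem on its own.

\begin{theorem}\label{t:main}
Let $\eps\in(0,1)$, and let $G=(V,E)$ be a digraph with weights in
$\{0\}\cup[1,W]$ that undergoes $\Delta$ edge insertions and weight decreases
and ends up with $m$ edges. One can deterministically maintain an explicit
matrix $d$ such that, after every update,
\[ \dist_G(s,t)\leq d(s,t)\leq (1+\eps)\cdot\dist_G(s,t)
   \qquad\text{for all } s,t\in V. \]
The total update time is
$O\big((mn+n^2\log n)\,\lambda^2\log(nW)/\eps+\Delta\big)$, where
$\lambda=O(\log(n\log(nW)/\eps))$.
\end{theorem}

Up to logarithmic factors, this matches the oblivious bound of~\cite{Ber16}. It
implies both parts of the main theorem of~\cite{GK25}, for all values of $\eps$
and $W$, and the second part no longer needs randomization.

\begin{corollary}[{cf.~\cite[Theorem~1.2]{GK25}}]\label{c:gk}
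The total update time of the deterministic data structure of
Theorem~\ref{t:main} is bounded by each of
\[ O\big(m^{3/2}n^{3/4}\log^2(nW)\log(n)/\eps^{3/2}+\Delta\big)
   \quad\text{and}\quad
   O\big(m^{4/3}n^{5/6}\log^3(nW)\log(n)/\eps^{7/3}+\Delta\big). \]
\end{corollary}

Besides the graph, the data structure consists of two matrices, a priority
queue, and one list per update. It has no shortcuts, hubs, sampling or resets.
The only outside result we use is the Fibonacci heap, and for
Corollary~\ref{c:gk} a binary heap would do.

The idea is to compare the estimates with the true distances in an earlier
version $H$ of the graph. Suppose we refuse to extend an $a\to b$ path only when
$H$ already had an $a\to b$ path that was nearly as short. A shortest path may
run into many such refusals. However, every vertex is a source, so after each
refusal we can continue the argument from the vertex where it occurred. Each
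loss is then relative to its own piece of the path, and the losses do not
compound. Lemma~\ref{l:key} makes this precise, and it is the one new ingredient
of the proof.

\subsection{Further related work}
The parts of the algorithm are all known. Lazy propagation is taken
from~\cite{CZ21,KMP22}, and the binary schedule of Section~\ref{s:apsp} is that
of~\cite{KMP22}. A global queue of vertex pairs, with paths extended at both
ends, is used in the exact fully dynamic algorithm of Demetrescu and
Italiano~\cite{DI04}. Forward and backward searches also cooperate
in~\cite{Ber16,GK25}, and approximate relaxation of pairs underlies~\cite{KL20}.
Losing one small factor per level of a hierarchy of graph versions is familiar
from the offline algorithm of~\cite{GK25} and the recursion of~\cite{Liu25}.

\subsection{Organization}
Section~\ref{s:prelims} fixes conventions. Section~\ref{s:propagate} presents
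the propagation procedure and the key lemma. Section~\ref{s:apsp} proves
Theorem~\ref{t:main} and Corollary~\ref{c:gk}.

\section{Preliminaries}\label{s:prelims}
An edge from $u$ to $v$ is written $uv$, and its weight in $G$ is $w_G(uv)$, or
just $w(uv)$. The weight of a path $P$ is $w(P)$. If $P$ is simple, $P[a,b]$ is
its subpath from $a$ to $b$. Distances and estimates may be infinite. By
$\deg(v)$ we mean the number of edges entering or leaving $v$ in the final
graph.

We assume that $n\geq 2$ and that $G$ starts with no edges, since initial edges
can be inserted one at a time. Loops are ignored, and of parallel edges only the
lightest is kept. We also assume $m\geq n$; Remark~\ref{r:few} covers smaller
$m$. Our priority queue is a Fibonacci heap~\cite{FT87}. On at most $N$ items,
it performs an insertion or a key decrease in $O(1)$ amortized time, and pops
the minimum in $O(\log N)$ amortized time.

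\section{Dijkstra-like propagation on pairs}\label{s:propagate}
Fix a parameter $q>1$. For every pair $(s,t)\in V\times V$ we store an
\emph{estimate} $d(s,t)$ and a \emph{reference value} $r(s,t)$. Initially, both
are $0$ if $s=t$ and $\infty$ otherwise. When $d(s,t)$ falls below $r(s,t)/q$,
we \emph{mark} the pair and set $r(s,t):=d(s,t)$. Reference values change in no
other way.

Each time an edge $uv$ is inserted or made lighter, we call $\PD(uv,A)$ of
Algorithm~\ref{a:propagate}, for a set of pairs $A$ to be chosen in
Section~\ref{s:apsp}. The call returns the set $L$ of the pairs it has marked.

\begin{algorithm}[ht]
\caption{Propagation on pairs}\label{a:propagate}
\begin{algorithmic}[1]
\Procedure{Propagate}{$uv,A$}
  \State $L:=\emptyset$; \ $Q:=$ a priority queue holding $A$, with keys
         $d(\cdot,\cdot)$
  \State $\RX(u,v,w(uv))$\label{line:edge}
  \While{$Q\neq\emptyset$}
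    \State pop a pair $(s,t)$ of minimum key from $Q$
    \State \textbf{for} each edge $tt'$ \textbf{do}
           $\RX(s,t',\,d(s,t)+w(tt'))$\label{line:fwd}
    \State \textbf{for} each edge $s's$ \textbf{do}
           $\RX(s',t,\,w(s's)+d(s,t))$\label{line:bwd}
  \EndWhile
  \State \Return $L$
\EndProcedure
\Statex
\Procedure{Relax}{$a,b,c$}
  \If{$c<d(a,b)$}
    \State $d(a,b):=c$ \Comment{a key decrease if $(a,b)\in Q$}
    \If{$q\cdot c<r(a,b)$} \Comment{mark $(a,b)$}
      \State $r(a,b):=c$; \ $L:=L\cup\{(a,b)\}$; \ $Q:=Q\cup\{(a,b)\}$
    \EndIf
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{observation}\label{o:basic}
The entries of $d$ and $r$ never increase and lie in $\{0\}\cup[1,\infty]$.
Initially and after each call to $\PD$, we have:
\begin{enumerate}[label=(\roman*),itemsep=1pt,topsep=2pt]
\item $\dist_G(s,t)\leq d(s,t)\leq r(s,t)\leq q\cdot d(s,t)$ for all
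      $s,t\in V$,
\item $d(u,v)\leq w(uv)$ for every edge $uv$.
\end{enumerate}
\end{observation}
\begin{proof}
Distances never increase. So, by induction and the triangle inequality, in each
call $\RX(a,b,c)$ we have $c\geq\dist_G(a,b)$ and $c\in\{0\}\cup[1,\infty]$. By
inspection, $\RX$ increases no entry and preserves $d\leq r\leq q\cdot d$.
Item~(ii) is ensured by line~\ref{line:edge}.
\end{proof}

\begin{definition}
A pair $(s,t)$ is \emph{relaxed} if $d(s,t')\leq d(s,t)+w(tt')$ for every edge
$tt'$ of $G$, and $d(s',t)\leq w(s's)+d(s,t)$ for every edge $s's$ of $G$.
\end{definition}

\begin{lemma}\label{l:dijkstra}
Suppose $\PD(uv,A)$ returns $L$. Then it pops precisely the pairs of $A\cup L$,
each of them once, and all these pairs are relaxed when it returns.
\end{lemma}
\begin{proof}
The pairs that ever enter $Q$ are those of $A\cup L$. When a pair $(s,t)$ with
key $\kappa$ is popped, all keys left in $Q$ are at least $\kappa$. As the
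weights are non-negative, it follows by induction that for the rest of the call
all keys in $Q$ and all values passed to $\RX$ are at least $\kappa$. Hence
$d(s,t)$ stays equal to $\kappa$ and $(s,t)$ does not re-enter $Q$.
Lines~\ref{line:fwd} and~\ref{line:bwd} make $(s,t)$ relaxed, and it remains so
because the other estimates can only decrease.
\end{proof}

We now come to the key lemma. Let $H$ be an earlier version of $G$, so that each
edge of $H$ is present in $G$ with the same or a smaller weight. Call a pair
$(a,b)$ \emph{old} (with respect to $H$) if
\[ \dist_H(a,b)\leq q\cdot d(a,b). \]

\begin{lemma}\label{l:key}
Suppose that $d(u,v)\leq w(uv)$ for every edge $uv$ of $G$, and that every pair
is relaxed or old. Then for all $s,t\in V$,
\[ \min\{d(s,t),\,\dist_H(s,t)\}\leq q^2\cdot\dist_G(s,t). \]
\end{lemma}
\begin{proof}
We may assume that $\dist_G(s,t)<\infty$. Let $P$ be a simple shortest $s\to t$
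path in $G$.

\emph{Forward along $P$.} Let $y$ be the last vertex of $P$ such that
\begin{equation}\label{eq:y}
  \dist_H(s,y)\leq q\cdot w(P[s,y]).
\end{equation}
It exists because $s$ qualifies. If $y=t$ we are done, so let $y\neq t$. We
claim that $d(y,x)\leq w(P[y,x])$ for every vertex $x$ after $y$ on $P$. For the
successor of $y$, this is the assumption on edges. Suppose the claim holds for
some $x\neq t$, and let $x'$ be the successor of $x$. If $(y,x)$ were old, we
would get
\[ \dist_H(s,x)\leq\dist_H(s,y)+q\cdot d(y,x)\leq q\cdot w(P[s,x]), \]
contrary to the choice of $y$. So $(y,x)$ is relaxed, and
$d(y,x')\leq d(y,x)+w(xx')\leq w(P[y,x'])$. This proves the claim. In
particular, $d(y,t)\leq w(P[y,t])$.

\emph{Backward along a path of $H$.} Let $R$ be a simple shortest $s\to y$ path
in $H$, and let $z$ be the first vertex of $R$ such that
\begin{equation}\label{eq:z}
  \dist_H(s,z)+d(z,t)\leq q\cdot w(P).
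\end{equation}
It exists because $y$ qualifies, by~\eqref{eq:y} and the claim. If $z=s$, then
$d(s,t)\leq q\cdot w(P)$ and we are done. Otherwise, let $z'$ precede $z$ on
$R$. If $(z,t)$ were relaxed, then $w_G(z'z)\leq w_H(z'z)$ would give
\[ \dist_H(s,z')+d(z',t)\leq\dist_H(s,z')+w_H(z'z)+d(z,t)
   =\dist_H(s,z)+d(z,t), \]
contrary to the choice of $z$. So $(z,t)$ is old, and by~\eqref{eq:z},
\[ \dist_H(s,t)\leq\dist_H(s,z)+q\cdot d(z,t)\leq q^2\cdot w(P).\qedhere \]
\end{proof}

\section{Incremental all-pairs shortest paths}\label{s:apsp}
This section proves Theorem~\ref{t:main}. What is left to specify is the value
of $q$ and the sets $A$.

\paragraph{Filtering the updates.}
We first limit the number of updates in the usual way~\cite{Ber16,GK25}. Every
insertion is \emph{accepted}. A weight decrease is accepted only if the last
accepted weight of that edge is more than $1+\eps/4$ times the new weight. Any
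other update is discarded in $O(1)$ time. Let $G_i$ be the graph formed by the
first $i$ accepted updates. Algorithm~\ref{a:propagate} is run on these graphs,
so they play the role of $G$ in Section~\ref{s:propagate}. While $G_i$ is the
latest of them, the input graph $G$ satisfies
\begin{equation}\label{eq:filter}
  \dist_G(s,t)\leq\dist_{G_i}(s,t)\leq(1+\eps/4)\cdot\dist_G(s,t)
  \qquad\text{for all } s,t\in V.
\end{equation}
Each edge has at most $K:=2+\log_{1+\eps/4}W$ accepted updates, so there are
$T\leq mK<n^2K$ of them in total. We put
\[ \lambda:=\lceil\log_2(n^2K)\rceil=O(\log(n\log(nW)/\eps))
   \qquad\text{and}\qquad q:=1+\frac{\eps}{8\lambda}. \]
Then $T<2^\lambda$ and $q^{2\lambda}\leq e^{\eps/4}$.

\paragraph{Handling an update.}
For $i\geq 1$, let $p(i)$ be the number obtained from $i$ by clearing the lowest
$1$ in its binary expansion. If the $i$-th accepted update concerns the edge
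$uv$, we apply it to the graph, and then compute and store
\[ L_i:=\PD\Big(uv,\ \bigcup_{p(i)<j<i}L_j\Big). \]
This is the whole algorithm.

\subsection{Estimate error analysis}
Let $d_i$ and $r_i$ be the two matrices after $i$ accepted updates have been
handled. Let $b(i)\leq\lambda$ be the number of ones in the binary expansion of
$i$.

\begin{lemma}\label{l:error}
For all $0\leq i\leq T$ and $s,t\in V$, we have
$d_i(s,t)\leq q^{2b(i)}\cdot\dist_{G_i}(s,t)$.
\end{lemma}
\begin{proof}
We use induction on $i$. The matrix $d_0$ is exact. Let $i\geq 1$ and $p:=p(i)$,
so that $b(p)=b(i)-1$.

By Lemma~\ref{l:dijkstra}, all pairs of $L_{p+1}\cup\dots\cup L_i$ are relaxed
after update $i$. Any other pair $(x,y)$ was not marked during updates
$p+1,\ldots,i$, so Observation~\ref{o:basic}(i) gives
\[ \dist_{G_p}(x,y)\leq r_p(x,y)=r_i(x,y)\leq q\cdot d_i(x,y). \]
That is, $(x,y)$ is old with respect to $G_p$. Together with
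Observation~\ref{o:basic}(ii), this shows that Lemma~\ref{l:key} applies to
$G_i$ and $H=G_p$. By the induction hypothesis,
$d_i(s,t)\leq d_p(s,t)\leq q^{2b(p)}\dist_{G_p}(s,t)$. Therefore
\[ d_i(s,t)\leq q^{2b(p)}\cdot\min\{d_i(s,t),\,\dist_{G_p}(s,t)\}
   \leq q^{2b(p)+2}\cdot\dist_{G_i}(s,t).\qedhere \]
\end{proof}

Observation~\ref{o:basic}(i), Lemma~\ref{l:error} and~\eqref{eq:filter} yield
the required guarantee:
\[ \dist_G(s,t)\leq d(s,t)\leq e^{\eps/4}(1+\eps/4)\cdot\dist_G(s,t)
   \leq e^{\eps/2}\cdot\dist_G(s,t)\leq(1+\eps)\cdot\dist_G(s,t). \]

\subsection{Running time analysis}
Let $\ell:=2+\log_q(2nW)=O(\lambda\log(nW)/\eps)$.

\begin{lemma}\label{l:count}
Each pair belongs to at most $\ell$ of the sets $L_j$, and each index $j$
belongs to at most $\lambda$ of the intervals $(p(i),i]$ with $i\leq T$.
Consequently, each pair is popped at most $\lambda\ell$ times overall.
\end{lemma}
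\begin{proof}
If $(s,t)\in L_j$, then $r_j(s,t)$ is finite, so $t$ is reachable from $s$ in
$G_j$. Lemma~\ref{l:error} then gives
$r_j(s,t)\leq q\cdot d_j(s,t)\leq q\cdot e^{\eps/4}nW\leq 2nW$. Each further
marking divides $r(s,t)$ by more than $q$. A reference value below $1$ is $0$,
and a pair with reference value $0$ is never marked again. This proves the first
claim.

The interval $(p(i),i]$ has length $2^k$ for some $k\in\{0,\ldots,\lambda-1\}$,
and $2^k$ divides $i$. Intervals of equal length are thus disjoint, which proves
the second claim. Finally, by Lemma~\ref{l:dijkstra}, update $i$ pops a pair at
most once, and only if the pair lies in $L_j$ for some $j\in(p(i),i]$.
\end{proof}

We keep the sets $L_j$ as lists, and use $n\times n$ arrays to look up edges and
to test membership in $Q$ and $L$ in constant time. Initialization and filtering
take $O(n^2+\Delta)$ time. By Lemma~\ref{l:count}, reading the lists to fill the
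queues takes $O(\lambda\sum_j(1+|L_j|))=O(\lambda T+\lambda\ell n^2)$ time, where
$T=O(m\ell)$. Popping a pair $(s,t)$ and executing lines~\ref{line:fwd}
and~\ref{line:bwd} for it takes $O(\log n+\deg(s)+\deg(t))$ amortized time. All
pops together thus cost
\[ O\Big(\lambda\ell\sum_{s,t\in V}\big(\log n+\deg(s)+\deg(t)\big)\Big)
   =O\big((mn+n^2\log n)\,\lambda^2\log(nW)/\eps\big). \]
This dominates all the other terms except $\Delta$, and Theorem~\ref{t:main}
follows.

\begin{proof}[Proof of Corollary~\ref{c:gk}]
We have
\[ \lambda^2=O\big(\log^2 n+(\log\log(4nW))^2+\log^2(1/\eps)\big)
            =O\big(\log^2(n)\log(nW)/\eps^{1/2}\big). \]
As $m\geq n$, the bound of Theorem~\ref{t:main} is therefore
\begin{equation}\label{eq:coarse}
  O\big(mn\log^2(n)\cdot\log^2(nW)\log(n)/\eps^{3/2}+\Delta\big).
\end{equation}
Moreover, $mn\leq m^{3/2}n^{1/2}$ and $mn\leq m^{4/3}n^{2/3}$. Since
$\log^2 n=O(n^{1/6})$, the factor $mn\log^2(n)$ is both $O(m^{3/2}n^{3/4})$ and
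$O(m^{4/3}n^{5/6})$.
\end{proof}

\begin{remark}\label{r:few}
For $m<n$, the bounds of Corollary~\ref{c:gk} have to be read as excluding the
$O(n^2)$ initialization, because any explicit data structure must write down its
first matrix. They then still hold. Only pairs of non-isolated vertices are ever
marked, and there are at most $2m$ such vertices. Summing over these pairs alone
replaces $mn$ by $m^2$ in~\eqref{eq:coarse}, and $m^2$ is again at most
$m^{3/2}n^{1/2}$ and at most $m^{4/3}n^{2/3}$.
\end{remark}

\end{document}
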